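\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{re}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{co}[defi]{Corollary}
\newtheorem{pr}[defi]{Proposition}
\numberwithin{equation}{section}

\title[A homotopy principle for polynomial mappings]{A homotopy principle for singularities of complex polynomial mappings}
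\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14R10, 58K30, 57R45.}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex affine variety of dimension $n$ and let $p>n$. We prove the homotopy principle for polynomial mappings $X\to\C^p$ and for every closed contact invariant set $\Sigma$ of jets, of any order and any codimension: each algebraic section of the jet bundle which avoids $\Sigma$ is algebraically homotopic to the jet of a polynomial mapping without singularities in $\Sigma$. The same holds for $p\le n$ if $\Sigma$ consists of jets of rank at most $p-2$.

As applications we obtain an algebraic version of Feit's theorem on mappings of rank at least $k$ and a cancellation theorem for singularities. Finally we determine which smooth subvarieties of $\C^n$ are loci of Whitney umbrellas of otherwise immersive polynomial mappings $\C^n\to\C^{n+1}$.
\end{abstract}

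\maketitle

\section{Introduction}

\noindent Two questions have accompanied the theory of singular mappings since Whitney's paper \cite{wh}: which singularities a general mapping has, and which of them can be removed by a better choice of the mapping. For complex polynomial mappings to the plane the first question was answered by Farnik, Jelonek and Ruas \cite{fjr,fjr2}. A general mapping has many singular points, and their number grows with the degree. This paper is about the second question.

For smooth mappings the answer is the homotopy principle: a class of singularities can be removed as soon as the corresponding problem about sections of a jet bundle has a solution. It was proved in increasing generality by Smale, Hirsch, Feit \cite{fe}, Eliashberg and du Plessis (see \cite{gr}), and for Thom--Boardman and contact invariant classes by Ando \cite{an1,an2}. On Stein manifolds Gromov and Eliashberg \cite{ge} treated holomorphic immersions and Forstneri\v c \cite{fo} treated submersions; the equidimensional case is the subject of the recent preprint \cite{eq}. These constructions use cut-off functions or transcendental approximation. One cannot just truncate a holomorphic solution, because the singularities come back near infinity. For polynomial mappings, transversality removes the classes of codimension greater than the dimension of the source \cite{fjr2}, and characteristic classes in Chow groups give obstructions \cite{bms}.

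We prove that the homotopy principle holds for polynomial mappings. Let $X$ be a smooth affine variety of dimension $n$ and let $\Sigma$ be a closed, contact invariant set of $r$-jets $(\C^n,0)\to(\C^p,0)$. Assume that
\begin{equation}\label{H}
p>n,\quad\text{or}\quad\text{all jets in $\Sigma$ have rank at most $p-2$.}
\end{equation}
Our main result (Theorem \ref{main}) is the following: \emph{every algebraic section of the jet bundle of $X$ which avoids $\Sigma$ is homotopic, through such sections, to the jet of a polynomial mapping $X\to\C^p$.} There is no restriction on the order or the codimension of $\Sigma$, and $(n,p)$ may lie outside Mather's nice dimensions. In particular, under (\ref{H}) the possibility of removing $\Sigma$ is a property of the vector bundle $TX$, and no differential equation enters.

Sections \ref{secJ} and \ref{secM} contain the tools. In Section \ref{secS} we make a section holonomic along one stratum of singularities, and in Section \ref{secH} we deduce the theorem. Section \ref{secA} gives applications. Every $X$ with trivial tangent bundle has a polynomial mapping to $\C^n$ of corank at most one. For $p\ge n$, singularities as in (\ref{H}) which can be removed on $X\times\C$ can be removed on $X$. A smooth subvariety of codimension two in $\C^n$ with normal bundle $\nu$ is the singular set of a polynomial mapping to $\C^{n+1}$ with only Whitney umbrellas if and only if $\nu\otimes\det\nu$ has a nowhere vanishing section.

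Several ideas come from earlier work. The induction over strata and the rotation of the kernel are due to Ando. Changing one component at a time is the method of Gromov and Eliashberg, and the algebraic solution of an underdetermined linear equation in Lemma \ref{linear} follows \cite[2.3.8]{gr}. Lemma \ref{general} is modelled on the transversality theorem of \cite{afkkz}. The new difficulty is that a polynomial correction cannot be localized: it must leave the deeper strata in place and must not create new points of them anywhere on $X$. We replace functions with small support by sequences which vanish to growing order along the deeper strata, and we control the loss of order uniformly.

Let us also state the limits of the result. We do not claim that the mappings obtained are proper, and we do not bound their degrees. For $p\le n$ condition (\ref{H}) excludes the singularities of rank $p-1$, among them the cusps of plane mappings. Some restriction of this kind is necessary (Remark \ref{sharp}).

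\section{Jets and formal solutions}\label{secJ}

Throughout, $X$ is a smooth irreducible affine variety of dimension $n$ and $A=\C[X]$. Sections and forms are algebraic. An \emph{arc} is a holomorphic immersion of a disc.

Let $\fm$ be the maximal ideal of $\cO=\C\{z_1,\ldots,z_n\}$ and let $J=(\fm/\fm^{r+1})^{\oplus p}$. We identify $J$ with the space of polynomial mappings of degree at most $r$ without constant term. The contact group $\cK$ acts on $J$ by $e\mapsto U\cdot(e\circ\varphi)$, where $U\in GL_p(\cO)$ and $\varphi$ is an automorphism of $(\C^n,0)$. This group is connected, and \emph{invariant} will mean $\cK$-invariant. The tangent space to the orbit of $e$ is the image of $\sum\fm\,\partial_ie+(e)\cO^p$, where $(e)$ is the ideal generated by the components of $e$.

Let $E\to X$ be the vector bundle with fibres $(\fm_x/\fm_x^{r+1})^{\oplus p}$ and let $\Gamma$ be its module of sections. For $f\in A^p$ let $jf\in\Gamma$ send $x$ to the jet of $f-f(x)$. An invariant set $V\subset J$ and a set $Y\subset X$ define the set $V_Y\subset E$ of jets of type $V$ over $Y$.

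\begin{defi}
Let $\Sigma\subset J$ be closed and invariant. A \emph{formal solution} is a section $\sigma\in\Gamma$ which does not meet $\Sigma_X$. Two formal solutions are \emph{homotopic} if they are joined by a finite chain of polynomial families $\sigma_t$, $t\in\C$, of formal solutions.
\end{defi}

Since $X$ is affine, sections lift to higher order. So we may increase $r$, replacing $\Sigma$ by its preimage. By Tougeron's theorem (see \cite[Ch. III, \S7]{gwpl}) the codimension of the closed set of jets with
$$\dim\cO^p\big/\big(\textstyle\sum\cO\,\partial_ie+(e)\cO^p+\fm^r\cO^p\big)\ge r$$
tends to infinity with $r$. We fix $r\ge p+3$ so that this codimension exceeds $n$, and we denote the complement of this set by $J^0$. For $e\in J^0$ Nakayama's Lemma gives $\fm^{r-1}\cO^p\subset\sum\cO\,\partial_ie+(e)\cO^p$. Hence the tangent space to the orbit of $e$ contains all terms of degree $r$, and the germ $\{e=0,\ \rank de<p\}$ is at most a point.

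Put $J_*=J$ if $p>n$, and let $J_*$ be the set of jets of rank at most $p-2$ if $p\le n$. Let $V\subset J_*$ be closed, irreducible and invariant, and let $i$ be the dimension of the kernel of its general jet. If $V\ne J$ then $i\ge1$ and $n-i\le p-2$, because for $p>n$ the immersive jets form one open orbit. The jets of rank $n-i$ have codimension $i(p-n+i)$, so in all cases
\begin{equation}\label{codim}
\codim V\ge 2i,\qquad n-\codim V<p.
\end{equation}
In particular either $V=J$ or $V$ is a cone of codimension at least two.

\begin{defi}
A smooth, dense, open and invariant subset $W$ of such a set $V$ is a \emph{stratum} if either $\codim W>n$, or $W\subset J^0$, the rank is constant on $W$ and the mapping
$$\Phi:\ker d_0e\ni k\mapsto\partial_ke\in J/T_eW$$
is injective for all $e\in W$.
\end{defi}

\begin{lem}\label{strata}
Every such $V$ contains a dense stratum.
\end{lem}

\begin{proof}
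Assume $\codim V\le n$ and take $W$ with all the properties except the last. Injectivity of $\Phi$ is an open and invariant condition. If it fails everywhere, then on some open subset of $W$ there is a holomorphic choice of $k(e)\in\ker d_0e\setminus\{0\}$ with $\partial_{k(e)}e\in T_eW$. Let $e_t$ be a trajectory of this vector field, and let $\gamma'(t)=k(e_t)$, $\gamma(0)=0$. Then $e_t(z)=e_0(z+\gamma(t))$. So the arc $\gamma$ lies in $\{e_0=0,\ \rank de_0<p\}$, which is impossible.
\end{proof}

\begin{defi}
A set $B\subset E$ is \emph{admissible} if it is a finite union of sets $V_Y$, with $V$ as above and $Y\subset X$ closed and irreducible. A point of $B$ is \emph{simple} if it lies on only one irreducible component of $B$ and is a smooth point of it.
\end{defi}

We will use the following count several times.

\begin{lem}\label{arcs}
Let $S$ be a smooth variety of dimension at most $n$, with a morphism of constant rank whose fibres have dimension at most $q$. Put $l=n+1$. Let $\Pi$ be an irreducible variety and let $\mathcal I$ be a constructible set of pairs $(\pi,\gamma)$, where $\pi\in\Pi$ and $\gamma$ is the $l$-jet of an arc in a fibre. Assume that $\mathcal I$ is stable under reparametrization and that for each $\gamma$ the corresponding parameters have codimension at least $ql$ in $\Pi$. Then a general $\pi$ occurs in no pair.
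\end{lem}

\begin{proof}
The jets $\gamma$ depend on at most $n+ql$ parameters, so $\dim\mathcal I\le\dim\Pi+n$. Reparametrizations act freely, so the non-empty fibres of $\mathcal I\to\Pi$ have dimension at least $l$.
\end{proof}

\section{Moving sections}\label{secM}

Let $B$ be admissible, let $I=I(B)\subset\C[E]$, and let $\cT$ be the $\C[E]$-module of vertical vector fields on $E$.

\begin{defi}
A \emph{move} for $B$ is a field $\vartheta=bv$, where $v\in\cT$ and $b\in\C[E]$ vanishes at every $e$ for which $e+\C v(e)$ meets $B$. It is a \emph{shear} if $v\in\Gamma$ and $v(b)=0$. To \emph{apply $\vartheta$ with time $w\in A$} to a section $\sigma$ is to replace $\sigma$ by $\sigma+w\vartheta(\sigma)$.
\end{defi}

A move changes neither the set $\sigma^{-1}(B)$ nor the values of $\sigma$ on it. By Nakayama's Lemma, two ideals $\fa,\tilde\fa$ with the same zeros and with $\tilde\fa+\fa^2=\fa$ are equal. Hence moves which change the functions $\sigma^*\lambda$, $\lambda\in I$, only modulo $(\sigma^*I)^2$ preserve the ideal $\sigma^*I$. This is the case if the times lie in $\sigma^*I$.

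\begin{lem}\label{moves}
Let $\cV\subset\cT$ be the submodule generated by shears and let $e\in E$.
\begin{enumerate}
\item If $e\notin B$ then $\cV=\cT$ near $e$.
\item If $e$ is a simple point of $B$ then $I^2\cT\subset I\cV$ near $e$.
\item Let $e$ be simple and let $t\in\cT$ satisfy $t(I)\subset I$. Then near $e$ the ideal $I$ is generated by functions $b\in I$ with the following property. For all $\sigma\in\Gamma$ and $w\in A$, two moves take $\sigma$ to a section congruent to $\sigma+w\,b(\sigma)t(\sigma)$ modulo $w(\sigma^*I)^2\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e$ lie over $x$. We trivialize $E$ near $x$ by \'etale coordinates; local data become global after multiplication by a function which does not vanish at $x$. Let $B^\circ\subset J$ be the union of the sets $V\ne J$ which occur in components $V_Y$ of $B$ with $x\in Y$. It has codimension at least two. So the line through $e$ in a general direction $v$ meets the projective closure of $B^\circ$ at most at $e$, and is not tangent to it. Thus the projection along $v$ is finite on $B^\circ$ and is a closed embedding over a neighbourhood of the image of $e$. If $e\notin B$, some $v$-invariant function in $I$ is non-zero at $e$. This proves (1).

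If $e$ is simple, the differentials of $v$-invariant functions in $I$ give all conormal vectors $\lambda$ of $B$ at $e$ with $\lambda(v)=0$. The pairs $(\lambda,v)$ with $\lambda(v)=0$ form an irreducible variety. Hence the image of $\cV$ in $I\cT/\fm_eI\cT$ contains $\lambda\otimes v$ for all these pairs, and so it contains all tensors of trace zero. If $\lambda(v)\neq0$, choose $u\in J$ and a conormal vector $\mu$ with $\lambda(u)=0$ and $\mu(u)=\lambda(v)$. Then
$$\lambda^2\otimes v=\lambda\,(\lambda\otimes v-\mu\otimes u)+\mu\,(\lambda\otimes u).$$
The elements $\lambda^2\otimes v$ span $I^2\cT/\fm_eI^2\cT$, so (2) follows from Nakayama's Lemma.

For (3) choose $v$ so that both $v$ and $v+t(e)$ are general. For $u=v$ and $u=v+t$ let $C_u$ be the closure of the set of $e'$ such that $e'+\C u(e')$ meets $B$. If $e$ lies on a component $J_Y$, then $C_u=B$ near $e$. Otherwise the variety $\{(e',\tau):e'+\tau u(e')\in B\}$ is proper over a neighbourhood of $e$. Its fibre over $e$ is the reduced point $(e,0)$, at which the variety is smooth. So near $e$ the set $C_u$ is smooth, with tangent space $TB+\C u=TB+\C v$ along $B$. In both cases $I(C_v)+I^2=I(C_{v+t})+I^2$ near $e$.

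Therefore $I(C_v)$ is generated near $e$ by functions $b$ for which there is $b_1\in I(C_{v+t})$ with $b-b_1\in I^2$. Apply the move $b_1(v+t)$ with time $w$, and then $bv$ with time $-w$. Since $v(b)$ and $t(b)$ lie in $I$, the first move changes $b(\sigma)$ only modulo $(\sigma^*I)^2$, and we get the required congruence. As $v$ varies these functions $b$ generate $I$ near $e$.
\end{proof}

\begin{lem}\label{general}
Let $\fa=\sigma^*I$. Let $E'\subset E$ be a subbundle which is spanned, at every point outside $B$, by shears with directions in $E'$. For all $l\ge0$ and $m\ge1$ there is a family $\sigma_\pi$, obtained from $\sigma$ by such shears with times in $\fa^m$ and parametrized by a non-empty open subset of an affine space, with the following property. For every $x\notin V(\fa)$, the mapping $\pi\mapsto j^l\sigma_\pi(x)$ is a submersion to the space of $l$-jets at $x$ of sections of $\sigma+E'$.
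\end{lem}

\begin{proof}
Take finitely many shears which span $E'$ outside $B$, and a finite dimensional subspace of $\fa^m$ which gives all $l$-jets at all points outside $V(\fa)$. A \emph{round} consists in applying these shears in turn with times in this subspace. Fix $x$. For every initial jet outside $B$, a round is a submersion at time zero, hence outside a proper closed set of times. Moreover a shear with a given time is an automorphism of $E$. So a composition of $n+1$ rounds is a submersion as soon as one of the rounds is, that is, outside a set of codimension at least $n+1$. As $x$ varies, these sets do not cover a dense set of parameters.
\end{proof}

\begin{lem}\label{newton}
Let $B\subset B'$ be admissible and assume that all points of $B'\setminus B$ are simple points of $B'$. There is an integer $a$ with the following property. Let $\fa=\sigma^*I(B)$, $\fa'=\sigma^*I(B')$ and $\tau-\sigma\in\fa^a\fa'^2\Gamma$. Then $\tau$ is an $\fa'$-adic limit of sections which are obtained from $\sigma$ by moves for $B'$ and have the same ideals $\fa$ and $\fa'$.
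\end{lem}

\begin{proof}
Let $\cV$ be generated by the shears for $B'$. By Lemma \ref{moves} we have $I(B)^bI(B')^2\cT\subset I(B')\cV$ for some $b$. Put $a=2b$. If $\tau-\sigma\in\fa^a\fa'^k\Gamma$ with $k\ge2$, then $\tau-\sigma=\sum w_\alpha\vartheta_\alpha(\sigma)$ with shears $\vartheta_\alpha$ and $w_\alpha\in\fa^b\fa'^{k-1}$. Apply them in turn with the times $w_\alpha$. Each changes the section by an element of $\fa^b\fa'^k\Gamma$, so the ideals are preserved, and the new difference lies in $\fa^a\fa'^{2k-1}\Gamma$. Now repeat.
\end{proof}

From now on we fix $\Sigma\subset J_*$ and a formal solution $\sigma^0$. In Section \ref{secS} sections are changed only by moves for sets containing $\Sigma_X$ and by unipotent contact transformations. Such a change is joined to the identity by a polynomial family of changes of the same kind, so it preserves the homotopy class.

\begin{defi}
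Let $B\supset\Sigma_X$ be admissible. A \emph{partial solution} for $B$ is a pair $(f,\fa)$, where $f\in A^p$ and $\fa\subset A$ is an ideal, such that $jf$ is an $\fa$-adic limit of formal solutions $\sigma$ homotopic to $\sigma^0$ with $\sigma^*I(B)=\fa$. A partial solution $(f',\fa')$ for $B'\supset B$ \emph{extends} $(f,\fa)$ if $\fa'\subset\fa$, $jf'\equiv jf$ modulo $\fa^2$, and $jf'(x)\notin B$ for $x\in V(\fa')\setminus V(\fa)$.
\end{defi}

Extension is transitive. The pair $(0,A)$ is a partial solution for $\Sigma_X$. At the other extreme, a partial solution for $E$ has $\fa=0$, and then $jf$ itself is a formal solution homotopic to $\sigma^0$.

\section{Adding a stratum}\label{secS}

The aim of this section is the following:

\begin{pr}\label{key}
Let $B\subset B'$ be admissible and let $(f,\fa)$ be a partial solution for $B$. Let $h\in A\setminus\{0\}$ vanish on $V(\fa)$, and assume that $X_h=\{h\neq0\}$ has \'etale coordinates. Assume that $B'\setminus B$ consists of simple points of $B'$ and equals $W_Y$, where $W$ is a stratum and $Y$ is a smooth irreducible closed subvariety of $X_h$. Then $(f,\fa)$ extends to a partial solution $(f',\fa')$ for $B'$ such that $jf'$ is transversal to $W_Y$ on $V(\fa')\setminus V(\fa)$.
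\end{pr}

The proof needs some preparation and four lemmas. Let $i$ be the dimension of the kernel of a general jet in $W$ and let $s=\dim Y-\codim W$. By (\ref{codim}) we have $s\le n-2i$ and $s<p$.

By Lemma \ref{newton} for the pair $B\subset B$, we may add to $f$ any multiple of a high power of $h$. So by the transversality theorem with parameters we can assume that $jf$ is transversal to $W_Y$. Put $S_\infty=(jf)^{-1}(W_Y)$. For $k\in\ker df$ the derivative of $jf$ along $k$ is $\Phi(k)$ modulo $TW$. Hence $f|_{S_\infty}$ is an immersion. Since $s<p$, we can choose the basis of $\C^p$ so that no coordinate direction is a point at infinity of $f(S_\infty)$. Then
\begin{equation}\label{noarc}
\text{no $p-1$ components of $f$ are simultaneously constant on an arc in $S_\infty$.}
\end{equation}

Let $\sigma_m\to jf$ be as in the definition of a partial solution. By Lemma \ref{general} we can take all $\sigma_m$ transversal to $W_Y$. Put $\fa_m=\sigma_m^*I(B')$ and $S_m=V(\fa_m)\cap X_h$. Since $B'\cap\{h=0\}\subset B$, there is $c_0$ such that
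\begin{equation}\label{c0}
\fa^{c_0}\subset(h)+\fa_m\quad\text{for all }m.
\end{equation}

We work with all $m$ at once. Let $\Lambda$ be the ring of sequences $(a_m)$ in $A[1/h]$ such that $h^ca_m\in A$ for some $c$ independent of $m$; two sequences which agree for large $m$ are identified. A sequence is \emph{null} if $a_m\in h^{k_m}A$ with $k_m\to\infty$. Null sequences form an ideal $N\subset\Lambda$ which is stable under differentiation, and they tend to zero $\fa$-adically. In \'etale coordinates $x$ on $X_h$, the sequence $\sigma=(\sigma_m)$ becomes a polynomial $\sigma(x,z)$ in $z$ with coefficients in $\Lambda^p$. The jet $jf$ becomes the truncated Taylor series of $f(x+z)-f(x)$. Put
$$\fs=\sigma^*I(B')\Lambda,\qquad R=\Lambda/\fs,\qquad M=N/N\fs.$$

Let $a$ be as in Lemma \ref{newton} for $B\subset B'$. By (\ref{c0}) we can write
\begin{equation}\label{dec}
\sigma=jg+\eps+\rho,\qquad\text{where $g=f$, $\eps$ is null and }\rho_m\in\fa_m^{a+2}\Gamma.
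\end{equation}
We will change $\sigma$ and $g$ by null sequences, keeping $\rho$ and the ideals $\fa,\fa_m$ fixed, and redefining $\eps$ by (\ref{dec}). The goal is to bring the coefficients of $\eps$ into $N\fs^2$. Note that a contact transformation over $\Lambda$ which, together with its inverse, is the identity modulo $N$ extends for large $m$ to an automorphism of $E$ over $X$. This automorphism preserves every $V_X$, hence also $B$, $B'$, $\fa$ and $\fa_m$.

A \emph{jet expression} is an element of $\Lambda$ which, up to a null sequence, is a fixed polynomial over $A[1/h]$ in the coefficients of $\sigma$ and their derivatives. Its \emph{limit} is the same polynomial evaluated on $jf$.

\begin{lem}\label{uniform}
Let $\fg\subset\Lambda$ be generated by finitely many jet expressions whose limits have no common zero on $S_\infty$.
\begin{enumerate}
\item Given any integers $k_m$, every null sequence is the sum of an element of $N(\fg+\fs)$ and a sequence with terms in $h^{k_m}A$.
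\item If the generators have no common zero on $S_m$ for large $m$, then $\fg+\fs=\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiply the generators by a fixed power of $h$, so that they lie in $A$ and converge $\fa$-adically to their limits. Let $\fg_m\subset A$ be generated by their $m$-th terms and $\fa_m$. Let $\fg_\infty$ be generated by their limits and $(jf)^*I(B')$. Then $V(\fg_\infty)\subset(jf)^{-1}(B)$. Since $(jf)^*I(B)+\fa^2=\fa$, there is $\alpha\in\fa$ such that $(1+\alpha)h$ vanishes on $(jf)^{-1}(B)$. Hence there is $c$ with $h^c\in\fg_\infty+\fa^k$ for all $k$. Taking $k=c_0(c+1)$ and using (\ref{c0}), we get $h^c\in\fg_m+h^{c+1}A$ for large $m$. By iteration $h^c\in\fg_m+h^kA$ for all $k$, which gives (1). In (2) the ideal $\fg_m$ contains some power of $h$, so it contains $h^c$.
\end{proof}

If $s<0$, then $\fs=\Lambda$ by this lemma and the goal is already reached. Assume $s\ge0$.

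The sequence $\sigma$ is an $R$-point of $W_Y$, so vector bundles on $W_Y$ give projective $R$-modules. Let $\cW\subset J\otimes R$ be the pullback of $TW$. Let $\omega=(\omega_1,\ldots,\omega_p):R^n\to R^p$ be the linear part of $\sigma$ and let $K=\ker\omega$. The kernel and the image of $\omega$ are direct summands, and $\Phi:K\to(J\otimes R)/\cW$ is split injective.

Apply Lemma \ref{uniform} to the minors which express transversality. We find that $d:\fs/\fs^2\to(R^n)^*$ is split injective of rank $n-s$, and that the mapping
$$\Psi=\partial_x\sigma:R^n\to(J\otimes R)/\cW$$
is surjective. Let $\Theta\subset R^n$ be the annihilator of $d\fs$. It is a direct summand of rank $s$, it acts by derivations on $R$ and on $M$, and $\Psi(\Theta)=0$.

Put $\nabla=\partial_x-\partial_z$ and $D\tau=\nabla\tau+\tau^{(1)}$, where $\tau^{(1)}$ is the linear part of $\tau$. Both are linear in a direction $\xi$ and are defined modulo terms of degree $r$, which lie in $\cW$. We have $D(jg)=0$. Hence over $R$ we have $D\eps=D\sigma$, and on $K$ this equals $\Psi-\Phi$ modulo $\cW$. \emph{From now on the coefficients of null quantities, such as $\eps$ and $D\eps$, are read in $M$.}

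We need two consequences of the chain rule. If $u\in GL_n(\Lambda)$ is $1$ modulo $N$ and $\sigma'(x,z)=\sigma(x,u^{-1}z)$, then $K'=uK$ and
\begin{equation}\label{source}
D\eps'(u\xi)\equiv\big(D\eps(\xi)+\partial_x\sigma((u-1)\xi)\big)\circ u^{-1}\pmod{M\otimes\cW'}.
\end{equation}
If $U(x,z)$ is an invertible $p\times p$ matrix which is $1$ modulo $N$ and $\sigma'=U\sigma$, then
\begin{equation}\label{target}
D\eps'=U\,D\eps+(U|_{z=0}-U)\,\omega+(\nabla U)\,\sigma.
\end{equation}
In both cases the transformation takes $\cW$ to $\cW'$. Recall also that $\cW$ contains all vectors with components in the ideal $(\sigma)$.

\begin{lem}\label{kernel}
We can arrange that $D\eps(K)\subset M\otimes\cW$. This property is preserved by the transformations in (\ref{target}).
\end{lem}

\begin{proof}
The second assertion follows from $\omega(K)=0$. For the first we can assume $i\ge1$. Choose $\delta:K\to M^n$ with $\Psi\delta=-D\eps|_K$ modulo $M\otimes\cW$. By (\ref{source}) it is enough to find $u$ with $(u-1)|_K=\delta$. Over $R$ we have $\Psi(1+\delta)=\Phi$, so $1+\delta$ is injective at every point of $S_m$.

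Write $R^n=K\oplus C$ and $1+\delta=(1+\delta_1,\delta_2)$. For a null sequence $\eta=(h^{k_m})$ with $k_m$ growing slowly enough we have $\delta=\eta^2\delta'$ with $\delta':K\to R^n$. For a constant $n\times n$ matrix $G$ let $\bar G:K\to C$ be the induced mapping, and put
$$\theta=\bar G(1+\delta_1)+\eta\delta_2':K\to C.$$
Let $k\neq0$ be a kernel vector at a point of $S_m$. If $(1+\delta_1)k=0$ then $\theta k\ne0$. Otherwise $\theta k=0$ imposes $n-i$ independent conditions on $G$. The lines $\C k$ depend on $s+i-1<n-i$ parameters. So for very general $G$ the mapping $\theta$ is injective at all points of $S_m$ for all large $m$, and likewise $G$ induces an injection $\ker df\to\C^n/\ker df$ on $S_\infty$. Lemma \ref{uniform} applies to the maximal minors of the matrix with blocks $\omega$ and $\omega(G+\mu)$, where $\mu$ is a null matrix extending $G\delta_1+\eta\delta_2'$. Hence $\theta$ has a left inverse $\kappa$ over $R$.

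The three transformations of $K\oplus C$
$$(v,w)\mapsto(v,w+\eta\bar Gv),\quad(v,w)\mapsto(v-\eta\delta_1'\kappa w,w),\quad(v,w)\mapsto(v,w-\eta\theta v)$$
take $(1+\delta_1,\delta_2)$ successively to $(1+\delta_1,\eta\theta)$, $(1,\eta\theta)$ and $(1,0)$. It remains to lift them to $\Lambda$. Let $P$ be a matrix over $\Lambda$ whose first $i$ columns reduce into $K$ and whose other columns reduce into $C$. For a matrix unit $e_{\alpha\beta}$ with $\alpha>i\ge\beta$, the matrix $Pe_{\alpha\beta}\,{\rm adj}(P)$ has square zero and reduces into $\Hom(K,C)$. Such matrices generate $\Hom(K,C)$, as one sees at each maximal ideal of $R$. The same holds for $\Hom(C,K)$. So each of the three transformations lifts to a product of matrices $1+wQ$ with $w\in N$ and $Q^2=0$. We take for $u$ the inverse of the product of these lifts.
\end{proof}

Now $\Psi=\Phi$ on $K$, while $\Psi(\Theta)=0$. Hence $K$ has a complement which contains $\Theta$. In particular $\omega_1,\ldots,\omega_p$ generate $\Theta^*$, so there are $\xi_1,\ldots,\xi_p\in\Theta$ with
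\begin{equation}\label{dual}
\textstyle\sum_k\omega_k(\xi)\,\xi_k=\xi\qquad\text{for }\xi\in\Theta.
\end{equation}
We choose them anew whenever $\omega$ changes.

\begin{lem}\label{linear}
We can arrange in addition that $\eps^{(1)}$ vanishes on $\Theta$.
\end{lem}

\begin{proof}
Assume $s\ge1$. In this proof all forms are restricted to $\Theta$, or to $S_m$. We change $g$, and we add null multiples of one component of $\sigma$ to another. On $S_m$ the common kernel of $\omega_1,\ldots,\omega_j$ has dimension at most $p-j$. Consider the condition

\smallskip
$(C_j)$\quad no arc in $S_m$ is annihilated by $\omega_1,\ldots,\omega_j$ and lies in the set where this kernel has dimension $p-j$.
\smallskip

\noindent It holds for $j=0$, because $s<p$. Suppose that $\eps_k^{(1)}=0$ for $k<j$, so that $\omega_k=dg_k$ on $S_m$, and that $(C_{j-1})$ holds. We treat the $j$-th component in three steps.

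\emph{Step 1.} Divide $S_m$ into smooth pieces on which $(g_1,\ldots,g_{j-1})$ has constant rank and the kernel of $\omega_1,\ldots,\omega_{j-1}$ has constant dimension. By $(C_{j-1})$ the fibres in each piece have dimension at most $p-j$. For $k>j$ replace $\sigma_k$ by $\sigma_k+a_k\sigma_j$, where the $m$-th term of $a_k$ is $h^m$ times a general polynomial of high degree. An arc annihilated by all the new $\omega_k$, $k\neq j$, contains a subarc in one of these fibres. The form $\omega_j$ does not vanish on its tangent vectors, so the $p-j$ functions $a_k$ are prescribed along it. By Lemma \ref{arcs} there is no such arc.

\emph{Step 2.} The module $\Theta^*/(\omega_k:k\ne j)$ is generated by $\omega_j$. So it equals $R/\fb$, where $\fb$ is the ideal of $s\times s$ minors of the forms $\omega_k$, $k\ne j$. By (\ref{dual}) the class of a form $\beta$ is $\beta(\xi)$, where $\xi=\xi_j$. We claim that
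\begin{equation}\label{onto}
M=\xi M+\fb M.
\end{equation}
Let $\fb_l$ be generated by $\fb,\xi\fb,\ldots,\xi^l\fb$. For $\mu\in M$ and $b\in\fb$, integration by parts gives
\begin{equation}\label{parts}
\mu\,\xi^l(b)\equiv(-1)^l\,\xi^l(\mu)\,b\pmod{\xi M}.
\end{equation}
Thus $\fb_lM\subset\xi M+\fb M$.

Modulo $\fb$, the field $\xi$ generates the common kernel of the $\omega_k$, $k\ne j$. This kernel is also generated by the fields of cofactors built from $s-1$ of these forms and the differentials of $n-s$ generators of $\fs$. Hence $\fb_l$ is generated by jet expressions, whose limits generate the analogous ideal on $S_\infty$. On $S_m$ or on $S_\infty$, a common zero of all the $\fb_l$ would lie on a trajectory of $\xi$ inside $V(\fb)$, and this is an arc annihilated by all $\omega_k$, $k\ne j$. By Step 1 and (\ref{noarc}) there is no such arc.

So Lemma \ref{uniform}(1) applies to $\fb_l$ for some $l$. It reduces (\ref{onto}) to sequences $(\mu_m)$ with $\mu_m\in h^{k_m}A$, where we may choose the $k_m$. Lift $\xi$ and generators of $\fb$ to $\Lambda$. For each large $m$, some power of $h$ is a combination, modulo $\fa_m$, of the $m$-th terms of finitely many $\xi^l(b)$. Apply (\ref{parts}) for this $m$ alone. It lowers the order of divisibility by $h$ by an amount which depends on $m$ but not on $\mu_m$. If the $k_m$ grow fast enough, all resulting sequences are null. This proves (\ref{onto}).

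Consequently $\eps_j^{(1)}=d\varphi+\sum_{k\ne j}b_k\omega_k$ with $\varphi,b_k$ null. Replace $g_j$ by $g_j+\varphi$ and $\sigma_j$ by $\sigma_j-\sum b_k\sigma_k$. Then $\eps_j^{(1)}=0$.

\emph{Step 3.} Let $j<p$. In Step 2 we may add to $\varphi$ any element of $\fb^2M$, adjusting the $b_k$. So we can take the jets of $g_j$ general on $S_m\setminus V(\fb)$. Suppose that an arc violates $(C_j)$. By $(C_{j-1})$, along a subarc the kernel of $\omega_1,\ldots,\omega_{j-1}$ has dimension $p-j$ and $\omega_j=dg_j$ vanishes on it. There $\omega_j$ is a combination of the other forms, so the subarc misses $V(\fb)$. The vanishing of $dg_j$ on this kernel, to order $l$ along the arc, imposes $(p-j)l$ independent conditions. Lemma \ref{arcs} now gives $(C_j)$.
\end{proof}

\begin{lem}\label{integrate}
We can arrange that $\eps$ has coefficients in $N\fs$ and $D\eps(R^n)\subset M\otimes\cW$.
\end{lem}

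\begin{proof}
Let $C\supset\Theta$ be a complement of $K$ and let $\ell:R^p\to C$ be a left inverse of $\omega|_C$. The polynomial $D\eps$ has no constant term. Apply (\ref{target}) with $U^{-1}$ a lift of $1-D\eps\circ\ell$ such that $U|_{z=0}=1$. On $C$ the first two terms of (\ref{target}) cancel. So now the components of $D\eps(\xi)$ lie in $M\cdot(\sigma)$ for $\xi\in C$. Together with Lemma \ref{kernel} this gives $D\eps(R^n)\subset M\otimes\cW$. By Lemma \ref{linear}, every component $\zeta$ of $\eps$ satisfies
\begin{equation}\label{flat}
\nabla_\xi\zeta\in M\cdot(\sigma)\quad\text{for all }\xi\in\Theta\qquad(\text{modulo }(z)^r).
\end{equation}

We claim that a polynomial $\zeta\in M[z]/(z)^{r+1}$ without constant term which satisfies (\ref{flat}) lies in $j(N\fs)+M\cdot(\sigma)^2$. The elements of this sum satisfy (\ref{flat}) themselves. So, by induction on the order $d$ of $\zeta$, it suffices to find an element of the sum with the same initial form.

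By (\ref{dual}) the mapping $\beta\mapsto\sum\beta(\xi_k)\omega_k$ is a projector on linear forms in $z$. Its kernel is $d\fs$, and its image $L$ lies in the span of the $\omega_k$. Write the initial form of $\zeta$ as $\sum\zeta_q$, where $\zeta_q$ has degree $q$ in $L$ and degree $d-q$ in $d\fs$. Then $\zeta_0$ is the initial form of an element of $j(N\fs^d)$, and for $q\ge2$ the form $\zeta_q$ is the initial form of an element of $M\cdot(\sigma)^2$. Finally $-\sum\sigma_k\nabla_{\xi_k}\zeta$ lies in $M\cdot(\sigma)^2$ by (\ref{flat}), has order at least $d$, and its part of degree $d$ is $\sum q\,\zeta_q$. This takes care of $\zeta_1$ and proves the claim.

Thus $\eps=j\varphi+H\sigma$ over $M$, where $\varphi$ is null and $H$ is a matrix with entries in $N\cdot(\sigma)$. Replace $g$ by $g+\varphi$ and $\sigma$ by $(1-H)\sigma$. Then $\eps=0$ over $M$, and by (\ref{target}) we still have $D\eps(R^n)\subset M\otimes\cW$.
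\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Since $d:\fs/\fs^2\to(R^n)^*$ is split injective, there is a derivation $\partial=\sum t_\alpha\,\partial/\partial x_\alpha$, with $t_\alpha\in\fs$, which is the identity on $\fs/\fs^2$. By Lemma \ref{integrate} we have $\eps\equiv\partial\eps$ modulo $N\fs^2$. Moreover $\partial_x\eps=D\eps$ over $M$, up to terms of degree $r$. Hence, modulo $N\fs^2$, the polynomial $\eps$ is a combination of elements of $\cW$ with coefficients in $N\fs$.

Along $W_Y$ the bundle $TW$ is spanned by vertical fields which preserve $I(B')$. So modulo $N\fs^2$ we can write $-\eps$ as a finite sum of terms $w\,b(\sigma)t(\sigma)$, with $w\in N$ and with $b,t$ as in Lemma \ref{moves}(3) for $B'$. Apply the corresponding pairs of moves in turn. Each pair changes $\sigma$ by terms in $N\fs$ and changes $\sigma^*\lambda$, for $\lambda\in I(B')$, by terms in $N\fs^2$. So for large $m$ the ideals $\fa,\fa_m$ are preserved, and the effects of the pairs add up modulo $N\fs^2$. Now $\eps$ has coefficients in $N\fs^2$.

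Fix a large $m$. A power of $h$ lies in $\fa$ and $\fa_m\subset\fa$, so (\ref{dec}) gives $\sigma_m-jg_m\in\fa^a\fa_m^2\Gamma$. By Lemma \ref{newton} the pair $(g_m,\fa_m)$ is a partial solution for $B'$, and its approximating sections meet $B$ only over $V(\fa)$. Since $g_m\to f$, it extends $(f,\fa)$. Near $S_m$ we have $(jg_m)^*I(B')=\fa_m$, which gives the transversality.
\end{proof}

\begin{re}\label{locus}
Suppose that $h=1$ and $B=\Sigma_X$, and that $\sigma^0$ is transversal to $W_Y$. Then we can start from $\sigma_m=\sigma^0$, and we get $\fa'=(\sigma^0)^*I(B')$.
\end{re}

\section{The homotopy principle}\label{secH}

\begin{pr}\label{extend}
A partial solution for $B$ extends to every admissible set $B'\supset B$.
\end{pr}

\begin{proof}
We use noetherian induction on $B'$, for all $B$ at once. Let $V_Y$ be a component of $B'$ not contained in $B$. By Lemma \ref{strata} there are a dense stratum $W\subset V$ and a smooth dense open set $Y^\circ\subset Y$ such that $W_{Y^\circ}$ misses $B$ and the other components of $B'$. The set $B_1=B'\setminus W_{Y^\circ}$ is admissible, so by induction we get an extension $(f_1,\fa_1)$ for $B_1$.

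If $Y\subset V(\fa_1)$, then the approximating sections satisfy $\fa_1^2\subset\sigma^*I(B')\subset\fa_1$. So this ideal is eventually constant, and together with $f_1$ it gives the required extension.

Otherwise choose $h\in\fa_1$ such that $\emptyset\neq Y_h\subset Y^\circ$ and $X_h$ has \'etale coordinates. By induction we extend $(f_1,\fa_1)$ to $(f_2,\fa_2)$ for $B_2=B'\setminus W_{Y_h}$. The set $B_2\setminus B_1$ lies over $\{h=0\}$, so $h$ vanishes on $V(\fa_2)$. Proposition \ref{key} applies to $B_2\subset B'$.
\end{proof}

For $p\le n$ the set $E$ is not admissible, and we need one more step.

\begin{lem}\label{last}
Let $2\le p\le n$ and let $(f,\fa)$ be a partial solution for $B=(J_*)_X$. Then there is $f'\in A^p$ such that $jf'$ is a formal solution homotopic to $\sigma^0$.
\end{lem}

\begin{proof}
Put $T=V(\fa)$ and let $\Omega$ be the module of $1$-forms on $X$. The set $B$ depends only on linear parts, so we work with tuples $\omega\in\Omega^p$. Call $\omega$ \emph{good} if $\omega^*I(B)=\fa$.

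Outside $B$ the $j$-th summand is spanned by shears with directions $v$ in this summand. Indeed, if the forms $\omega_k$, $k\neq j$, are independent at a given point, take one of their maximal minors as the coefficient. Otherwise take a coordinate of the wedge product of $v$, $\omega_j$ and suitable $p-2$ of the other forms; it is non-zero for general $v$, because $p\le n$. So for some $b\ge1$ and all $j$, the module generated by these shears contains $I(B)^b$ times every field in the $j$-th summand. Let $\fc$ be any ideal. If $\beta-\omega_j\in\fa^{2b}\fc^k\Omega$, then as in Lemma \ref{newton} shears with times in $\fa^b\fc^k$ bring the difference into $\fa^{2b}\fc^{2k}\Omega$. Hence:

\smallskip
$(*)$\quad if $\omega$ is good and $\beta-\omega_j\in\fa^{2b}\fc\,\Omega$, then shears in the $j$-th summand take $\omega$ to good tuples whose $j$-th forms converge $\fc$-adically to $\beta$.
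\smallskip

Put $a=2b+r$ and start from the linear part $\omega$ of an approximating section with $\omega\equiv df$ modulo $\fa^a$. We keep $\omega$ good and keep this congruence. Suppose that $\omega_k=df_k'$ for $k<j$, and that on $X\setminus T$ no fibre of $F=(f_1',\ldots,f'_{j-1})$ contains an arc of critical points of $F$. Put $q=n-j+1$. Let $Z\supset T$ be the set where the forms $\omega_k$, $k\ne j$, are dependent.

\emph{Step 1.} We arrange that no arc in $Z\setminus T$ is annihilated by all $\omega_k$, $k\neq j$. Such an arc has a subarc $\gamma$ in the regular part of a fibre of $F$, which has dimension $q$. Along $\gamma$ the restrictions of the $t=p-j$ forms $\omega_{j+1},\ldots,\omega_p$ to the fibre satisfy a linear relation. This is impossible if $t=0$. If $t>0$, perturb these forms by Lemma \ref{general}. Given the $l$-jet of $\gamma$, the relation depends, to order $l$ and up to a factor, on $(t-1)l$ parameters. It imposes $ql$ conditions on the jets of the forms, and their vanishing on $\gamma'$ imposes $(t-1)l$ more. So Lemma \ref{arcs} applies.

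\emph{Step 2.} Now fix the forms $\omega_k$, $k\ne j$, and call $\alpha\in\Omega$ good if it completes them to a good tuple. We claim that for every closed $Y$ with $T\subset Y\subset Z$ there are $\varphi\in A$ and a good $\alpha\equiv\omega_j$ modulo $\fa^a$ such that
$$\alpha-d\varphi\in\fa^aI(Y)\Omega.$$
For $Y=T$ apply $(*)$ to $\beta=df_j$ and $\fc=\fa$. Let $Y\ne T$. By Step 1 there is $h\in\fa$ such that $Y_h$ is non-empty and smooth and the forms $\omega_k$, $k\ne j$, span its cotangent spaces. Thus for some $c$ the image of the $A$-linear mapping
$$I(Y)\oplus A^{p-1}\ni(\psi,(b_k))\mapsto d\psi+\textstyle\sum_{k\neq j}b_k\omega_k\in\Omega/I(Y)\Omega$$
contains all multiples of $h^c$. By noetherian induction the claim holds for $Y'=Y\cap\{h=0\}$. By $(*)$ with $\fc=\fa I(Y')$, we can assume that $\alpha-d\varphi\in h^m\Omega+I(Y)^m\Omega$ with $m$ as large as we like. Then for suitable $\psi\in I(Y)$ and $b_k\in A$ we have
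$$\big(\alpha-h^{m-c}\textstyle\sum b_k\omega_k\big)-d(\varphi+h^{m-c}\psi)\in h^{m-c-1}I(Y)\Omega+I(Y)^m\Omega.$$
The first bracket is good, so the claim follows for $Y$.

Take $Y=Z$. All forms on the line through $\alpha$ and $d\varphi$ agree on $Z$ and are congruent modulo $\fa^a$, so they are good. Replace $\omega_j$ by $d\varphi$ and put $f_j'=\varphi$.

\emph{Step 3.} We may still add to $f_j'$ a general element of $\fa^{a+1}I(Z)^2$. Suppose that a fibre of $(F,f_j')$ contains an arc of critical points outside $T$. Along a subarc $F$ is a submersion and $df_j'$ vanishes on $\ker dF$. Since $\rank\omega\ge p-1$, this subarc misses $Z$. To order $l$ we get $ql$ conditions on $f_j'$, so by Lemma \ref{arcs} there is no such arc. We can pass to $j+1$.

At the end $\omega=df'$. All our changes are polynomial homotopies which are constant on $T$ and have rank at least $p-1$ outside $T$. We lift them to $E$ by a splitting of the projection to linear parts. The resulting formal solution has linear part $df'$, and it equals $jf'$ on $T$ because $a\ge r$. The line joining it to $jf'$ consists of formal solutions.
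\end{proof}

We can now state and prove the main theorem. Recall that $(n,p)$ lies in the \emph{nice dimensions} if $J$ has only finitely many orbits outside a closed invariant set of codimension greater than $n$ \cite{ma}.

\begin{theo}\label{main}
Let $X$ be a smooth complex affine variety of dimension $n$. Let $\Sigma$ be a Zariski closed, contact invariant set of $r$-jets $(\C^n,0)\to(\C^p,0)$ which satisfies (\ref{H}). Then every formal solution is homotopic to $jf$ for a polynomial mapping $f:X\to\C^p$ which has no singularity in $\Sigma$. If $p>n$ and $(n,p)$ lies in the nice dimensions, then $f$ can be chosen with a stable germ at every point.
\end{theo}

\begin{proof}
We may treat the components of $X$ separately. If $p=1\le n$ then $\Sigma$ is empty and there is nothing to prove. By Proposition \ref{extend} the partial solution $(0,A)$ for $\Sigma_X$ extends to $(J_*)_X$. For $p>n$ this set is $E$ and we are done. For $p\le n$ we apply Lemma \ref{last}.

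In the nice dimensions the strata of codimension at most $n$ can be taken to be orbits. For $p>n$ every point $x\in X$ enters the set $V(\fa)$ in some application of Proposition \ref{key}. There $jf$ becomes transversal to its orbit at $x$, and later extensions do not change $jf$ modulo $\fm_x^2$. For $r>p$, transversality to the contact orbit is equivalent to stability of the germ \cite{ma}.
\end{proof}

\begin{re}\label{sharp}
Condition (\ref{H}) cannot be dropped. Let $p=n$, let $\Sigma$ be the set of all singular jets, and let $X$ be a product of $n$ once punctured elliptic curves. The invariant forms $\omega_1,\ldots,\omega_n$ give a formal solution. All units on $X$ are constant. So for a mapping $f$ without singularities the exact form $df_1\wedge\ldots\wedge df_n$ would be a non-zero constant multiple of $\omega_1\wedge\ldots\wedge\omega_n$, which is not exact.
\end{re}

\section{Mappings with prescribed singularities}\label{secA}

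Taking for $\Sigma$ the jets of rank less than $k$, we get the algebraic form of Feit's theorem:

\begin{co}
Let $k<p$. There is a polynomial mapping $X\to\C^p$ of rank at least $k$ at every point if and only if there are $p$ regular $1$-forms on $X$ which have rank at least $k$ at every point. In particular, if $TX$ is trivial then $X$ has a polynomial mapping to $\C^n$ of corank at most one.
\end{co}

In the nice dimensions contact invariance is not needed for existence:

\begin{co}
Let $p>n$ with $(n,p)$ in the nice dimensions. Let $\Sigma\subset J$ be closed and stable under changes of coordinates in the source and in the target. If some section of $E$ avoids $\Sigma_X$, then some polynomial mapping $X\to\C^p$ has no singularity in $\Sigma$.
\end{co}

\begin{proof}
Apply Theorem \ref{main} to $\bigcap_{g\in\cK}g\Sigma$. We get $f$ with stable germs such that the contact orbit of $jf(x)$ is never contained in $\Sigma$. The orbit of a stable jet under changes of coordinates is dense in its contact orbit \cite{ma}. Hence $jf(x)\notin\Sigma$.
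\end{proof}

\begin{co}
Let $p\ge n$ and let $\Sigma$ be a closed invariant set of jets $(\C^{n+1},0)\to(\C^{p+1},0)$ of rank at most $p-1$. Let $\Sigma'$ be the set of jets $e:(\C^n,0)\to(\C^p,0)$ with $e\times{\rm id}\in\Sigma$. Then some polynomial mapping $X\times\C\to\C^{p+1}$ avoids $\Sigma$ if and only if some polynomial mapping $X\to\C^p$ avoids $\Sigma'$.
\end{co}

\begin{proof}
One implication is clear. For the other, take a formal solution $\sigma$ on $X\times\C$. Make it transversal to the rank strata by Lemma \ref{general} and restrict it to a general slice $X\times\{t\}$. There the locus of rank $k$ has dimension at most $n-(n+1-k)(p+1-k)\le k-1$. So after a general linear change in the target, the linear part of $\sigma_{p+1}$ vanishes nowhere on the slice.

Divide the bundle of jet algebras by $\sigma_{p+1}$. The quotient is the truncated symmetric algebra of a projective module $\Omega'$ with $\Omega'\oplus A\cong\Omega\oplus A$. By Suslin's theorem \cite{su}, stably isomorphic projective $A$-modules of rank $n$ are isomorphic, so $\Omega'\cong\Omega$. The images of $\sigma_1,\ldots,\sigma_p$ then form a formal solution for $\Sigma'$ on $X$, and Theorem \ref{main} applies.
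\end{proof}

Our method can also prescribe the singular set. A \emph{Whitney umbrella} is a germ equivalent to $(x_1,\ldots,x_{n-1},y)\mapsto(x_1,\ldots,x_{n-1},y^2,x_1y)$. These are exactly the stable germs $\C^n\to\C^{n+1}$ with local algebra $\C[y]/(y^2)$.

\begin{theo}
Let $Z\subset\C^n$ be a smooth closed subvariety of pure codimension two, with normal bundle $\nu$. The following conditions are equivalent:
\begin{enumerate}
\item there is a polynomial mapping $\C^n\to\C^{n+1}$ which has a Whitney umbrella at every point of $Z$ and is an immersion outside $Z$,
\item the bundle $\nu\otimes\det\nu$ has a nowhere vanishing algebraic section.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\omega$ be an $(n+1)\times n$ polynomial matrix whose maximal minors generate $I(Z)$. By the Hilbert--Burch Theorem its cokernel is $I(Z)$. So on $Z$ the cokernel of $\omega$ is $\nu^*$, and its kernel is the line bundle $K\cong\det\nu^*$. Let $W$ be the orbit of jets with local algebra $\C[y]/(y^2)$. A section with linear part $\omega$ lies in $W$ at a point of $Z$ if and only if its quadratic part gives there a non-zero element of
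$$\Hom(K^{\otimes2},\nu^*)\cong\nu\otimes\det\nu.$$
Taking $\omega=df$ we see that (1) implies (2).

Assume (2). By Forster's bound \cite{for}, a module with at most $k-\dim A/\mathfrak p$ local generators at each prime $\mathfrak p$ has $k$ generators. So $I(Z)$ has $n+1$ generators. The module of relations is projective, hence free by the Quillen--Suslin Theorem. This gives a matrix $\omega$ as above. Lift the section from (2) to a quadratic part. We get a formal solution $\sigma^0$ for the set $\Sigma$ of singular jets outside $W$. It meets $W_X$ transversally, exactly along $Z$.

The orbit $W$ is a stratum. By Remark \ref{locus} there is a partial solution for $(\overline W)_X$ with ideal $I(Z)$. Extend it to $E$ by Proposition \ref{extend}. The resulting mapping is an immersion outside $Z$. Along $Z$ its jet lies in $W$ and is transversal to $W$, so its germs there are Whitney umbrellas.
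\end{proof}

\begin{re}
Condition (2) holds for all complete intersections, and for every $Z$ if $n\le3$. For $n=4$ we have $c_2(\nu)=0$ by the self-intersection formula. By Murthy's theorem \cite{mu}, a bundle of rank two on a smooth affine surface has a nowhere vanishing section if and only if its second Chern class is zero. So for $n=4$ condition (2) says that $2K_Z^2=0$ in $CH_0(Z)$.
\end{re}

\end{document}
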